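\documentclass[notitlepage]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\Al}{\mathfrak{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\LL}{\mathsf{L}}
\newcommand{\ass}{\mathsf{ass}}
\newcommand{\mc}{\mathcal}
\newcommand{\on}{\operatorname}
\newcommand{\End}{\on{End}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\st}{\on{star}}
\newcommand{\tT}{\widetilde{T}}
\newcommand{\bY}{\overline{Y}}

\title[Toeplitz Quantization of Quasi-Hamiltonian Manifolds]{Berezin--Toeplitz Quantization of Quasi-Hamiltonian Manifolds}
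\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a Berezin--Toeplitz quantization of every compact prequantized quasi-Hamiltonian $G$-manifold, for $G$ compact, simple and simply connected. It takes place in the unitary fusion category of level $k$ representations of the loop group. The multiplicities of the space of states are the Riemann--Roch numbers of the reduced spaces. As $k\to\infty$, braided commutators of observables converge to the anchor of the cotangent Lie algebroid, and the double braiding converges to the group valued moment map.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $G$ be a compact, simple and simply connected Lie group. A quasi-Hamiltonian $G$-manifold \cite{AMM} has a moment map with values in $G$ itself. It need not be symplectic, but it carries a quasi-Poisson bivector \cite{AKM}. Such manifolds have been quantized in two ways. Index theory \cite{MW,AMW1,Mei2,Song,LS} produces an element of the level $k$ Verlinde ring, but no observables. Deformation quantization \cite{EE,LBS2} produces, for certain classes of examples, an algebra of observables in Drinfeld's category. That algebra is defined over formal power series, and has neither states nor a norm. For a compact symplectic manifold, Berezin--Toeplitz quantization \cite{BMS,MM} supplies the states and the observables together.

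Our aim is to do the same for group valued moment maps. We prove the following for every compact prequantized quasi-Hamiltonian $G$-manifold $M$, as the level $k$ tends to infinity.
\begin{enumerate}
\renewcommand{\labelenumi}{qT-\arabic{enumi}}
\item The index of $M$ is the class of an object $H_k$ of the unitary fusion category, on which the equivariant matrix valued functions on $M$ act. Products, norms and traces of these operators converge to those of the functions.
\item Their braided commutators, multiplied by $k$, converge to the anchor of the Lie algebroid $T^*M$ of Li-Bland and \v Severa \cite{LBS1}.
\item The double braiding around $H_k$ converges to the moment map.
\end{enumerate}
We make no K\"ahler assumption and no regularity assumption on the moment map.

The fusion category has no fibre functor, so we cannot simply multiply sections by functions and project. Instead we work locally over the Weyl alcove. There $M$ is described by a symplectic cross-section, and its bivector differs from that of the cross-section by a dynamical $r$-matrix \cite{AKM}. We show that over the same region the fusion category is described by the representations of a compact group. The description is unitary up to $O(1/k)$, uniformly up to the walls, and the first correction to the braiding is the same $r$-matrix. Ordinary Toeplitz operators on the cross-sections then give local quantizations of $M$. These agree up to $O(1/k)$, which is enough to glue them.

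Some special cases and ingredients have a history. Conjugacy classes were quantized in the fusion category, at a physical level of rigour, by Alekseev, Recknagel and Schomerus \cite{ARS}. March\'e and Paul \cite{MP} showed that $SU(2)$ curve operators on two small surfaces are Toeplitz operators. The link between products of intertwiners and dynamical $r$-matrices goes back to the chiral WZW model; see \cite{EV,BFP,EE}. Our derivation of the Knizhnik--Zamolodchikov equation adapts the one in \cite{EFK}, and the use of cut cross-sections follows \cite{MW,AMW1}.

\subsection*{Overview}
In \S~\ref{s:back} we collect the results that we quote and state the main theorem. In \S~\ref{s:cat} we study the fusion category at large level; the manifold plays no role there. In \S~\ref{s:toep} we quantize the cross-sections, compare the results, and prove the theorem. Examples are given in \S~\ref{s:ex}.

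\section{Background and statement of results}\label{s:back}
Let $(\cdot,\cdot)$ be the invariant bilinear form on $\g_\CC$ for which long roots have square length $2$, and let $\bt\in\g_\CC\otimes\g_\CC$ be its inverse. We give $\g$ the inner product $-(\cdot,\cdot)/4\pi^2$, so that dual bases of $\g$ satisfy $\sum e_i\otimes e^i=-4\pi^2\bt$. Let $\h\subset\ii\g$ be a real Cartan subalgebra, identified with its dual. Choose root vectors with $(x_\alpha,x_{-\alpha})=1$ and $x_\alpha^\dagger=x_{-\alpha}$. We write $\varrho$ for the Weyl vector, $h^\vee$ for the dual Coxeter number, and $\Al\subset\h$ for the closed alcove. The letters $V,W$ denote finite dimensional unitary representations of $G$.

\subsection{Quasi-Hamiltonian $G$-manifolds}
If $G$ acts on $M$, let $\rho(y)$ be the vector field generating $\exp(-\tau y)$. For a bivector $\pi_M$, define $\pi_M^\sharp$ by $\beta(\pi_M^\sharp\alpha)=\pi_M(\alpha,\beta)$.

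\begin{definition}\cite{AMM,AKM,LBS1}
A \emph{quasi-Hamiltonian $G$-manifold} is a $G$-manifold $M$ with an invariant bivector $\pi_M$ and an equivariant map $\Phi:M\to G$, such that
\begin{itemize}
\item $[\pi_M,\pi_M]$ is the image under $\rho$ of the Cartan trivector,
\item $\pi_M^\sharp\Phi^*dF=\frac12\sum\Phi^*\big((e_i^L+e_i^R)F\big)\rho(e^i)$ for $F\in C^\infty(G)$, and
\item the map $\mathbf a=\pi_M^\sharp+\frac12\rho\circ\rho^*:T^*M\to TM$ is bijective.
\end{itemize}
\end{definition}

By \cite[Theorem 1]{LBS1}, $\mathbf a$ is the anchor of a Lie algebroid structure on $T^*M$. From now on $M$ is compact and connected. Our observables are the elements of the $*$-algebras
$$\mc O(V)=C^\infty(M,\End V)^G.$$
For $f\in\mc O(V)$ and $g\in\mc O(W)$ we apply $\mathbf a$ to matrix entries, and put
\begin{equation}\label{e:bracket}
\{f,g\}_{\mathbf a}=\langle df,\mathbf a(dg)\rangle=-\pi_M(df,dg)-2\pi^2\rho(\bt)(df,dg)\ \in\mc O(V\otimes W).
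\end{equation}
The moment map defines an element $\Phi_V\in\mc O(V)$.

\subsection{Cross-sections and prequantization}\label{s:cross}
Let $\hat\g=\g_\CC[u,u^{-1}]\oplus\CC\mathbf k$ be the affine Lie algebra. If $x$ has weight $\alpha$, a root or zero, we attach to $xu^n$ the affine root $\gamma(\xi)=\alpha(\xi)+n$, a function on $\h$. A point $a\in\Al$ grades $\hat\g$ by $\deg(xu^n)=\gamma(a)$. Write
$$\hat\g=\n_a^-\oplus\kk_a\oplus\n_a$$
for the parts of negative, zero and positive degree. The middle part is the complexified Lie algebra of a compact connected subgroup $K_a$ of the central extension of the loop group. Evaluation at $u=1$ makes $K_a$ a circle extension of the centralizer $G_a$ of $\exp(2\pi\ii a)$. We split this extension infinitesimally by $y\mapsto\hat y$, where $\hat x_\alpha=x_\alpha u^{-\alpha(a)}$, and $\hat y=y-(a,y)\mathbf k$ for $y\in\h$. Put
$$\st(a)=\{\xi\in\Al\mid\gamma(\xi)>0\text{ whenever }\gamma(a)>0\}.$$
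This is an open neighbourhood of $a$ in $\Al$. If $b\in\st(a)$, then $K_b\subset K_a$ and $\n_b=\n_a\oplus\n_{ab}$, where $\n_{ab}=\n_b\cap\kk_a$.

Define $\xi:M\to\Al$ by requiring $\Phi$ to be conjugate to $\exp(2\pi\ii\xi)$. The part of a space lying \emph{over} a subset of $\Al$ is the preimage of that subset under $\xi$. The cross-section at $a$ is
$$Y_a=\Phi^{-1}\big(\on{Ad}(G_a)\exp(2\pi\ii\st(a))\big).$$
We need the cross-section and exponentiation theorems of \cite[\S\S~7--8]{AKM}; see also \cite{AMM,MW}. In our conventions they say the following.
\begin{itemize}
\item $G\times_{G_a}Y_a$ is the part of $M$ over $\st(a)$. On $Y_a$ we have $\Phi=\exp(2\pi\ii a)\exp(2\pi\ii m)$, for a unique smooth equivariant map $m=m_a:Y_a\to\ii\g_a$ conjugate under $G_a$ to $\xi-a$.
\item $Y_a$ is symplectic. Its Poisson bivector $\pi_a$ satisfies $\pi_a^\sharp d(m,y)=2\pi\ii\rho(y)$ for $y\in\g_a$. If $b\in\st(a)$, then $Y_b$ is the usual symplectic cross-section of $Y_a$.
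\item Along $Y_a$,
\begin{equation}\label{e:AKM}
\pi_M=\pi_a-2\pi\ii\,\rho\big(r_a(m)\big).
\end{equation}
\end{itemize}
Here $r_a$ is the smooth $G_a$-equivariant function determined by
\begin{equation}\label{e:r}
r_a(\xi-a)=\sum_\alpha\Big(\sum_{n\in\mathbb Z,\ n\neq-\alpha(a)}\frac1{\alpha(\xi)+n}\Big)x_{-\alpha}\otimes x_\alpha,\qquad\xi\in\st(a).
\end{equation}
The inner sum is taken symmetrically. It equals $\pi\cot\pi\alpha(\xi)$, minus $1/\alpha(\xi-a)$ when $\alpha(a)\in\mathbb Z$. The sign in \eqref{e:AKM} is the one forced by the moment map condition. We normalize the symplectic form by $\omega_a(\pi_a^\sharp\alpha,\pi_a^\sharp\beta)=\pi_a(\alpha,\beta)$.

\begin{definition}
A \emph{prequantization} of $M$ at level $k$ is a family of $K_a$-equivariant Hermitian line bundles over the $Y_a$, with connections of curvature $-2\pi\ii k\omega_a$, compatible with the inclusions $Y_b\subset Y_a$. We require that $\mathbf k$ act on sections by $k$, and that
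\begin{equation}\label{e:kostant}
\hat y\cdot s=\nabla_{\rho(y)}s+k(m,y)s.
\end{equation}
\end{definition}

A prequantization of the Hamiltonian loop group space associated with $M$ restricts to such a family \cite{AMM,MW}. We fix one at level $k_0$. Its powers prequantize $M$ at all levels $k\in k_0\mathbb N$.

For a weight $\mu\in k\Al$, let $\on{RR}_k(\mu)$ be the Riemann--Roch number of the prequantized reduced space of $M$ at $\mu/k$. If that space is singular, the number is defined as in \cite{MS}. It can be computed in any cross-section $Y_a$ with $\mu/k\in\st(a)$ \cite{MW,MS}. These numbers are the coefficients of Meinrenken's quantization of $M$ in the Verlinde ring \cite{AMW1,Mei2}.

\subsection{The fusion category}\label{s:fus}
Put $\kappa=k+h^\vee$. Let $\LL(\mu)$ be the irreducible unitary $\hat\g$-module of level $k$ and highest weight $\mu\in k\Al$. Finite sums of these modules form a ribbon category $\mc C_k$, with product $\boxtimes$, associator $\ass$, braiding $\sigma$ and twist $e^{2\pi\ii L_0}$. For large $k$, let $V_k$ be the object whose space of lowest energy vectors is $V$. On that space $L_0$ acts by an operator $\Delta_V=O(1/k)$. The following three facts are part of the construction of $\mc C_k$; see \cite{TK,HL} for the first two.

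\begin{enumerate}
\renewcommand{\labelenumi}{C-\arabic{enumi}}
\item Morphisms $V_k\boxtimes X\to X'$ correspond to \emph{primary fields}. These are maps $\varphi(v)$ from $X$ to the algebraic completion of $X'$, linear in $v\in V$, with $[xu^n,\varphi(v)]=\varphi(xv)$. The identity of $V_k\boxtimes X$ corresponds to a universal field $\varphi_{V,X}$. One puts $\varphi(v,z)=z^{L_0}\varphi(z^{-\Delta_V}v)z^{-L_0}$.

\item For large $k$, the lowest energy component of $\varphi_{V,W_k}(v)w$ defines an isomorphism $\jmath:(V\otimes W)_k\to V_k\boxtimes W_k$. It identifies $\sigma$ with $\on{flip}\circ\,e^{\pi\ii\bt/\kappa}$. The matrix elements of $\varphi_{V,W_k\boxtimes X}(v,1)\varphi_{W,X}(w,z)$ converge for $0<z<1$. The associator is given by the operator product expansion, whose leading term as $z\to1$ is
\begin{equation}\label{e:ope}
\ass\,\varphi(v,1)\varphi(w,z)=(\jmath\boxtimes1)\,\varphi_{V\otimes W,X}\big((1-z)^{\bt/\kappa}(v\otimes w)\big)+O\big((1-z)^{1/2}\big).
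\end{equation}

\item $\mc C_k$ is a unitary braided tensor category, for Gui's inner product on fusion products \cite{Gui}. Positivity of that inner product for all $G$ and $k$ is \cite[Theorem 5.5]{Ten}. We use its defining property. For irreducible $V$, the formal adjoint $\bar v\mapsto\varphi_{V,X}(v)^\dagger$ is a primary field. The corresponding morphism $\bar V_k\boxtimes(V_k\boxtimes X)\to X$ is $(\on{ev}\boxtimes1)\circ\ass$, where $\on{ev}\circ\jmath$ is induced by the canonical pairing $\bar V\otimes V\to\CC$, up to a scalar of modulus one.
\end{enumerate}

We use $\ass$ and $\jmath$, without further mention, to regard endomorphisms of $(V\otimes W)_k\boxtimes X$ as endomorphisms of $V_k\boxtimes(W_k\boxtimes X)$. Let
$$\hat\sigma=\ass^{-1}(\sigma\boxtimes1)\,\ass:\ V_k\boxtimes(W_k\boxtimes X)\to W_k\boxtimes(V_k\boxtimes X).$$
The \emph{braided commutator} of $A\in\End(V_k\boxtimes X)$ and $A'\in\End(W_k\boxtimes X)$ is
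$$[A,A']_\sigma=\big[\hat\sigma^{-1}(1\boxtimes A)\hat\sigma,\ 1\boxtimes A'\big]\ \in\End\big(V_k\boxtimes(W_k\boxtimes X)\big).$$
Finally, $\on{Tr}$ denotes the categorical trace. It is positive, and it weights the multiplicity space of $\LL(\eta)$ by the quantum dimension
\begin{equation}\label{e:qdim}
\prod_{\alpha>0}\frac{\sin(\pi(\alpha,\eta+\varrho)/\kappa)}{\sin(\pi(\alpha,\varrho)/\kappa)}.
\end{equation}

\subsection{Main result}
All estimates below are in operator norm, for fixed observables, as $k\to\infty$.

\begin{theorem}\label{main}
Let $M$ be a compact connected quasi-Hamiltonian $G$-manifold, prequantized at level $k_0$. For all large $k\in k_0\mathbb N$ there is an object $H_k$ of $\mc C_k$, and there are linear maps
$$T_k:\mc O(V)\to\End(V_k\boxtimes H_k),$$
defined for each $V$ once $k$ is large enough, with the following properties. Let $f,f'\in\mc O(V)$ and $g\in\mc O(W)$.
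\begin{enumerate}
\item\label{m1} The multiplicity of $\LL(\mu)$ in $H_k$ is $\on{RR}_k(\mu)$.
\item\label{m2} $T_k(1)=1$ and $T_k(f^*)=T_k(f)^*$. If $\lambda:V\to W$ and $\lambda':W\to V$ are $G$-maps, then $T_k(\lambda f\lambda')=(\lambda_k\boxtimes1)T_k(f)(\lambda'_k\boxtimes1)$.
\item\label{m3} $T_k(f)T_k(f')=T_k(ff')+O(1/k)$, and $T_k(1_V\otimes g)=1\boxtimes T_k(g)+O(1/k)$.
\item\label{m4} The braided commutators satisfy
$$[T_k(f),T_k(g)]_\sigma=\frac{\ii}{2\pi k}\,T_k\big(\{f,g\}_{\mathbf a}\big)+o(1/k).$$
\item\label{m5} $\sigma_{H_k,V_k}\,\sigma_{V_k,H_k}=T_k(\Phi_V)+o(1)$.
\item\label{m6} $\|T_k(f)\|\to\sup_M\|f\|$. Moreover, there is an invariant measure $\nu$ of full support on $M$, independent of $V$, such that
$$k^{-\dim M/2}\on{Tr}T_k(f)\longrightarrow\int_M\on{tr}f\,d\nu.$$
\end{enumerate}
\end{theorem}

The proof is completed in \S~\ref{s:proof}.

\begin{remark}[Symplectic Parallel]
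For a compact prequantized Hamiltonian $G$-manifold, replace $\mc C_k$ by the category of representations of $G$. Then $H_k$ is the kernel of a Dirac operator, and $T_k(f)$ is multiplication by $f$ followed by projection. The braiding is the flip, and only the bivector survives in (\ref{m4}). Statement (\ref{m1}) becomes ``quantization commutes with reduction''. In Theorem~\ref{main}, the role of the matrix algebra $\End(H_k)$ is played by the algebra $H_k\boxtimes\bar H_k$ in $\mc C_k$.
\end{remark}

\begin{remark}
It is observed in \cite[\S~3]{LBS1} that the functions on a manifold with coisotropic stabilizers and zero bivector form a braided-commutative algebra in Drinfeld's category. Their anchor vanishes. Statement (\ref{m4}) shows that, at integral level, the anchor measures the failure of braided commutativity.
\end{remark}

\begin{remark}
The theorem concerns the first order in $1/k$, and the construction involves choices. We do not prove a full asymptotic expansion or a uniqueness statement.
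\end{remark}

\section{The fusion category at large level}\label{s:cat}
Fix $a\in\Al$ and a compact set $S\subset\st(a)$. Choose $0<\epsilon<1$ such that $\gamma\geq\epsilon$ on $S$ for every affine root with $\gamma(a)>0$. An object $X$ is \emph{supported in} $S$ if $\mu/k\in S$ for each of its summands $\LL(\mu)$. In this section $X$ is such an object and $k$ is large. The constants depend on $a,S,V,W$, but not on $X$ or $k$.

\subsection{Tops}
The \emph{top} of an object $X'$ is the subspace $X'^a$ annihilated by $\n_a$. Let $P_a$ be the orthogonal projection onto it. The top $E_a(\mu)$ of $\LL(\mu)$ is the irreducible $K_a$-module of highest weight $\mu$. So $X'\mapsto X'^a$ is a fully faithful functor, and it preserves adjoints and norms. We use the same letter for a morphism and for its restriction to tops.

Let $K_a$ act on $V$ through $G_a$, and define the $K_a$-map
$$J_{V,X}=J^a_{V,X}:V\otimes X^a\to(V_k\boxtimes X)^a,\qquad v\otimes e\mapsto P_a\varphi_{V,X}(v)e.$$
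It is natural in $V$ and in $X$.

\begin{lemma}\label{l:iso}
$J_{V,X}$ is an isomorphism. In particular, each summand $\LL(\eta)$ of $V_k\boxtimes\LL(\mu)$ has $\eta-\mu$ a weight of $V$.
\end{lemma}
\begin{proof}
Take $X=\LL(\mu)$. A highest weight $\eta$ of $V\otimes E_a(\mu)$ differs from $\mu$ by a weight of $V$. It is dominant for $K_a$, and $\gamma(\eta/k)>0$ when $\gamma(a)>0$. Hence $\eta\in k\Al$. It remains to show, for every weight $\eta\in k\Al$, that restriction to tops is a bijection from primary fields $V\otimes\LL(\mu)\to\LL(\eta)$ to $\Hom_{K_a}(V\otimes E_a(\mu),E_a(\eta))$.

Such a field is a $\hat\g$-invariant form on $\LL(\eta)^\vee\otimes V\otimes\LL(\mu)$. Here $\LL(\eta)^\vee$ is the restricted dual, and $\hat\g$ acts on $V$ by evaluation at $u=1$. Induce $E_a(\mu)$ from $\kk_a+\n_a$, and $E_a(\eta)^*$ from $\kk_a+\n_a^-$. By the Poincar\'e--Birkhoff--Witt theorem, invariant forms on the product of $V$ with these two induced modules correspond bijectively to $K_a$-invariant forms on $E_a(\eta)^*\otimes V\otimes E_a(\mu)$. This proves injectivity. For surjectivity we must check that each such form descends to the irreducible quotients. We may assume that $\eta-\mu$ is a weight of $V$.

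The kernel of the map onto $\LL(\mu)$ is generated by highest weight vectors, one for each simple affine root $\gamma$ with $\gamma(a)>0$ \cite[Corollary 10.4]{Kac}. The weight of this vector is $\mu-n\alpha$, where $\alpha$ is the linear part of $\gamma$ and $n\geq\epsilon k$. An invariant form on the product of a lowest weight module, $V$ and a highest weight module is determined by its values on the two generators. It therefore vanishes unless their weights add up to minus a weight of $V$. For large $k$, $\eta-\mu+n\alpha$ is not a weight of $V$. So the form vanishes on the kernel. The same argument applies to $\LL(\eta)^\vee$.
\end{proof}

\subsection{The associator revisited}
Let $\Omega$ act on the irreducible $K_a$-module of level $k$ and highest weight $\eta$ by the scalar
$$\Omega(\eta)=\tfrac12|\eta+\varrho-\kappa a|^2.$$
The vector $\varrho-h^\vee a$ pairs to $1$ with every simple coroot of $\g_a$. Hence, for dual bases $y_p,y^p$ of $(\g_a)_\CC$, we have $\Omega=\frac12\sum\hat y_p\hat y^p+\hat\zeta+\text{const}$, where $\zeta$ is central and independent of $k$. On $W\otimes X^a$ we consider the self-adjoint operator
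\begin{equation}\label{e:B}
B=\kappa^{-1}\big(\Omega_{W\otimes X^a}-1\otimes\Omega_{X^a}\big)=\kappa^{-1}\sum_py_p\otimes\hat y^p+O(1/k).
\end{equation}
It is uniformly bounded, since $\hat y=O(k)$ on $X^a$.

For $s>0$, let $x_{s,p}$ be an orthonormal basis of the degree $s$ part of $\hat\g$. The Sugawara formula, that is, the Casimir identity \cite[\S\S~2.6, 12.8]{Kac}, can be written
\begin{equation}\label{e:sug}
\kappa\ell=\Omega+\mc N,\qquad\ell=L_0-a+\text{const},\qquad\mc N=\sum_{s>0}\sum_px_{s,p}^\dagger x_{s,p}.
\end{equation}
Here $a\in\h$ acts as an element of $\hat\g$, and the constant is the same for all modules of level $k$. We have $[\ell,x_{s,p}]=-sx_{s,p}$. The operator $\mc N$ is nonnegative, and its kernel is the top.

Let $\bt_s\in\g_\CC\otimes\g_\CC$ be the value of $\sum_px_{s,p}^\dagger\otimes x_{s,p}$ at $u=1$. Then $\bt_{s+1}=\bt_s$ and $\sum_{0<s\leq1}\bt_s=\bt$. On $V\otimes W\otimes X^a$ put
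\begin{equation}\label{e:e}
e(z)=\frac1{1-z}\Big(\sum_{0<s\leq1}z^{s-1}\,z^B\bt_sz^{-B}-\bt\Big),\qquad0<z<1.
\end{equation}
Write $J_{V,W,X}=J_{V,W_k\boxtimes X}(1\otimes J_{W,X})$. By Lemma~\ref{l:iso} there is a unique automorphism $\Psi$ of $V\otimes W\otimes X^a$ with
\begin{equation}\label{e:Psi}
\ass\,J_{V,W,X}\,\Psi=(\jmath\boxtimes1)J_{V\otimes W,X}.
\end{equation}

\begin{lemma}\label{l:kz}
We have $\|e(z)\|\leq Cz^{\epsilon/2-1}$, and
$$\Psi=1-\kappa^{-1}\int_0^1e(z)\,dz+O(k^{-2}).$$
\end{lemma}
\begin{proof}
Take $X=\LL(\mu)$. The second leg of $\bt_s$ lies in the $e^{2\pi\ii s}$-eigenspace of $\on{Ad}\exp(2\pi\ii a)$, which is a $K_a$-module. So $\bt_s$ has a nonzero block from the $\eta$-isotypic to the $\eta'$-isotypic part of $W\otimes E_a(\mu)$ only if $\alpha=\eta'-\eta$ is a weight of that eigenspace. On this block, $z^s\,z^B\bt_sz^{-B}$ is $\bt_s$ times the power of $z$ with exponent
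$$s+\frac{\Omega(\eta')-\Omega(\eta)}\kappa=\gamma(\mu/k)+O(1/k).$$
Here $\gamma=\alpha+s-\alpha(a)$ is an affine root with $\gamma(a)=s>0$, so the exponent is at least $\epsilon/2$. There are at most $(\dim W)^2$ blocks. This proves the bound on $e(z)$ near $z=0$. Near $z=1$, the expression in parentheses in \eqref{e:e} is $O(1-z)$, because $B$ is bounded.

Now define $F(z)$ on $V\otimes W\otimes E_a(\mu)$ by
$$F(z)(v\otimes w\otimes e)=P_a\,\varphi(v)\,z^{\ell-\Omega(\mu)/\kappa}\,\varphi(w)\,e,$$
using the universal fields. This equals $P_a\varphi(v,1)\varphi(z^{\Delta_W-a}w,z)e$. So it converges for $0<z<1$, and \eqref{e:ope} and \eqref{e:Psi} give
\begin{equation}\label{e:at1}
\lim_{z\to1}F(z)(1-z)^{-\bt/\kappa}=J_{V,W,X}\Psi.
\end{equation}
Since $w\otimes e\mapsto\varphi(w)e$ intertwines $\Omega$, the map $U(z)=F(z)z^{-B}$ is given by $P_a\varphi(v)z^{\mc N/\kappa}\varphi(w)e$. Hence $U(z)\to J_{V,W,X}$ as $z\to0$.

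To differentiate $F$, insert \eqref{e:sug} between the two fields. Move $x_{s,p}$ to the right, where it kills $e$, and move $x_{s,p}^\dagger$ to the left, where $P_a$ kills it. The first move produces $z^s\varphi(x_{s,p}w)$ and the second produces $-\varphi(x_{s,p}^\dagger v)$. Therefore
$$zF'=F\Big(B-\kappa^{-1}\sum_{s>0}z^s\bt_s\Big),\qquad\text{that is,}\qquad U'=-\kappa^{-1}U\Big(e(z)+\frac{\bt}{1-z}\Big).$$
The function $U_1=U(1-z)^{-\bt/\kappa}$ satisfies $U_1'=-\kappa^{-1}U_1e_1$, where $e_1=(1-z)^{\bt/\kappa}e(z)(1-z)^{-\bt/\kappa}$. For large $k$,
$$\|e_1(z)-e(z)\|\leq Ck^{-1}z^{\epsilon/2-1}(1-z)^{-1/2}|\log(1-z)|,$$
which is integrable on $(0,1)$. Solving the equation by iteration gives
$$U_1(1)=J_{V,W,X}\Big(1-\kappa^{-1}\int_0^1e(z)\,dz+O(k^{-2})\Big).$$
Finally $z^B=1+O(1-z)$, so $U_1(1)$ is the limit in \eqref{e:at1}.
\end{proof}

\subsection{The inner product and the braiding revisited}
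We call a family of isomorphisms $A$ \emph{almost unitary} if $A^*A=1+O(1/k)$.

\begin{lemma}\label{l:unit}
$J_{V,X}$ is almost unitary. So is $\jmath$.
\end{lemma}
\begin{proof}
We may take $V$ irreducible. Compose the morphism described in C-3 with $J_{\bar V,V,X}$. By the definition of $J$, the result sends $\bar v'\otimes v\otimes e$ to
$$P_a\varphi(v')^\dagger P_a\varphi(v)e=J_{V,X}(v'\otimes\cdot\,)^*J_{V,X}(v\otimes e).$$
By C-3 and \eqref{e:Psi}, the same map is a phase times $(\text{pairing}\otimes1)\Psi^{-1}$. Since $\Psi=1+O(1/k)$, it follows that $J_{V,X}^*J_{V,X}$ is a phase plus $O(1/k)$. This operator is positive, so the phase is $1+O(1/k)$. The statement about $\jmath$ is the case $a=0$, $X=W_k$.
\end{proof}

\begin{lemma}\label{l:braid}
We have $\hat\sigma J_{V,W,X}=J_{W,V,X}\circ\on{flip}\circ R$, where
\begin{equation}\label{e:R}
R=1+\kappa^{-1}\Big(\pi\ii\,\bt+\int_0^1\big(e(z)-e_{21}(z)\big)dz\Big)+O(k^{-2}).
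\end{equation}
The subscript $21$ means that the roles of $V$ and $W$ are exchanged. Furthermore, with $B$ acting on $V\otimes X^a$,
\begin{equation}\label{e:mon}
J_{V,X}^{-1}\,\sigma_{X,V_k}\sigma_{V_k,X}\,J_{V,X}=(e^{2\pi\ii a}\otimes1)\,e^{2\pi\ii B}+O(1/k).
\end{equation}
\end{lemma}
\begin{proof}
By C-2 and \eqref{e:Psi}, $R=\Psi_{21}e^{\pi\ii\bt/\kappa}\Psi^{-1}$. Now apply Lemma~\ref{l:kz}.

The double braiding is the twist of $V_k\boxtimes X$ divided by the twists of the two factors. By \eqref{e:sug}, the twist acts on any top as a fixed constant times $e^{2\pi\ii\Omega/\kappa}e^{2\pi\ii a}$, and $e^{2\pi\ii a}$ is central in $K_a$. So the left side of \eqref{e:mon} is $(e^{2\pi\ii(a-\Delta_V)}\otimes1)e^{2\pi\ii B}$.
\end{proof}

\subsection{Changing the point $a$}
Suppose that $b\in\st(a)$ and $S\subset\st(b)$. Then $X^b$ is the subspace of $X^a$ annihilated by $\n_{ab}$. Let $\Sigma$ be the subspace of $V\otimes X^a$ annihilated by $\n_{ab}$, and let
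$$Q:V\otimes X^b\to\Sigma$$
be the restriction of the orthogonal projection onto $\Sigma$.

\begin{lemma}\label{l:Q}
$J^b_{V,X}=J^a_{V,X}Q$, and $Q$ is almost unitary.
\end{lemma}
\begin{proof}
By definition, $J^b$ is the restriction of $P_bJ^a$ to $V\otimes X^b$. In any unitary $K_a$-module, the orthogonal projection onto the $\n_{ab}$-invariants is the projection along the image of $\n_{ab}^\dagger$. It therefore commutes with all $K_a$-maps, and in particular with $J^a$. The second claim follows from Lemmas~\ref{l:iso} and~\ref{l:unit}, applied at $a$ and at $b$.
\end{proof}

\section{Toeplitz operators on cross-sections}\label{s:toep}

\subsection{Charts}\label{s:charts}
For $a\in\Al$, choose a rational polytope $S_a\subset\st(a)$ which is a neighbourhood of $a$ in $\Al$. Its new facets should be in general position and meet the walls through $a$ orthogonally. Nonabelian symplectic cutting \cite{Woo}, \cite[\S~6]{Mei1}, \cite{AMW1} along $S_a$ turns $Y_a$ into a compact Hamiltonian $K_a$-orbifold $\bY_a$. We label the facets so that the prequantum bundle of level $k_0$ descends. The maps $m$ and $\xi$ descend as well, $\xi(\bY_a)\subset S_a$, and $\bY_a$ coincides with $Y_a$ over the interior of $S_a$ in $\Al$.

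Let $\Al_a(n)$ be the open ball in $\Al$ with centre $a$ and radius $n\delta_a$. Choose $\delta_a>0$ so that $\Al_a(9)\subset S_a$. Pick finitely many points $a$, called \emph{charts}, such that the balls $\Al_a(1)$ cover $\Al$. List them in order of increasing $\delta_a$. If $b$ precedes $a$ and the closures of $\Al_a(4)$ and $\Al_b(4)$ meet, then $b\in\Al_a(9)\subset\st(a)$. Over the overlap we then have
$$Y_a=K_a\times_{K_b}Y_b,\qquad TY_a|_{Y_b}=TY_b\oplus\rho(\g_a\cap\g_b^\perp),$$
and the sum is symplectically orthogonal.

An invariant compatible almost complex structure on $Y_b$ \emph{induces} one on $K_a\times_{K_b}Y_b$: on the second summand, declare $\rho(\n_{ab}^\dagger)$ to be the $(0,1)$ part. The induced structure is compatible. Indeed, $2\pi\ii\,\omega_a(\rho(x),\rho(y))=(m_a,[x,y])$, and the affine roots of $\n_{ab}$ are positive on $\st(b)$.

We choose invariant compatible almost complex structures on the $\bY_a$, one chart at a time. We require the structure on $\bY_a$ to be induced from that on $\bY_b$ near the closure of $\Al_a(4)\cap\Al_b(4)$, for every earlier $b$. These requirements are consistent, since inducing in two stages is the same as inducing in one. They can be met, since the compatible complex structures on a symplectic vector space form a contractible space.

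\subsection{Quantization in a chart}
Let $D$ be the $\on{Spin}^c$ Dirac operator of $\bY_a$, acting on $(0,\bullet)$-forms with values in the prequantum bundle of level $k$. Let $\mc H_a=\ker D$, with orthogonal projection $\Pi_a$. For a function $h$ on $\bY_a$, put $\tT(h)=\Pi_ah\Pi_a$. We quote the following from \cite[Theorem 1.1 and the section on orbifolds]{MM} and \cite{DLM}. Here $k$ is large and $2n=\dim Y_a$.
\begin{enumerate}
\renewcommand{\labelenumi}{B-\arabic{enumi}}
\item $\mc H_a$ consists of even forms, and the nonzero spectrum of $D^2$ is bounded below by $ck$ for some $c>0$. By the Lichnerowicz formula, $\|\nabla s\|^2\leq Ck\|s\|^2$ for $s\in\mc H_a$.
\item For smooth scalar functions $h,h'$,
$$\tT(h)\tT(h')=\tT(hh')+O(1/k),\qquad[\tT(h),\tT(h')]=\frac{\tT(\pi_a(dh,dh'))}{2\pi\ii k}+O(k^{-2}).$$
\item $\dim\mc H_a=O(k^n)$, and $k^{-n}\on{tr}\tT(h)\to\int h\,\omega_a^n/n!$ for $h$ supported in the smooth part.
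\end{enumerate}
We apply $\tT$ entrywise to matrix valued functions.

Since quantization commutes with reduction for orbifolds \cite[\S~2]{MS}, B-1 gives
\begin{equation}\label{e:QR}
\mc H_a=\bigoplus_{\mu/k\in S_a}E_a(\mu)\otimes N_a(\mu),\qquad\dim N_a(\mu)=\on{RR}_k(\mu)\ \text{ for }\mu/k\in\Al_a(4).
\end{equation}
Thus $\mc H_a$ is the top of the object $H_a=\bigoplus\LL(\mu)\otimes N_a(\mu)$, which is supported in $S_a$.

\begin{lemma}\label{l:loc}
For $s\in\mc H_a$ we have $\|k^{-1}\hat ys-(m,y)s\|\leq Ck^{-1/2}\|s\|$. If $s$ is $\mu$-isotypic, then
$$\big\||\xi-\mu/k|\,s\big\|\leq Ck^{-1/2}\|s\|,$$
with $C$ independent of $\mu$.
\end{lemma}
\begin{proof}
On forms, \eqref{e:kostant} holds up to a bundle endomorphism that does not depend on $k$. So the first claim follows from B-1.

Let $s$ be a highest weight vector of weight $\mu$. Apply the first claim to $y\in\h$ and to the positive root vectors of $K_a$. Since $|(m,x_{-\alpha})|=|(m,x_\alpha)|$, we obtain $\||m-(\mu/k-a)|\,s\|\leq Ck^{-1/2}\|s\|$. Passing to the dominant conjugate does not increase distances, so $|\xi-\mu/k|\leq|m-(\mu/k-a)|$. This proves the second claim for $s$. The function $|\xi-\mu/k|$ is invariant, so by Schur's lemma the claim holds on the whole isotypic component.
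\end{proof}

We will use this in the following form. Let $s,s'$ be sums of isotypic vectors of $\mc H_a$ with $\mu/k$ in a given set. Let $h$ be a bounded function vanishing over a fixed uniform neighbourhood of that set. Functions of $\xi$ preserve isotypic components, so
\begin{equation}\label{e:loc}
\|hs\|\leq Ck^{-1/2}\|s\|,\qquad|\langle s',hs\rangle|\leq Ck^{-1}\|s\|\,\|s'\|.
\end{equation}

For $h\in C^\infty(\bY_a,\End V)^{K_a}$, define $T_a(h)\in\End(V_k\boxtimes H_a)$ by its restriction to the top:
$$T_a(h)=J_{V,H_a}\,\tT(h)\,J_{V,H_a}^{-1}.$$
If $h'$ is a second such function, with values in $\End W$, put
$$\{h,h'\}_a=-\pi_a(dh,dh')-2\pi\ii\,\big[[h\otimes1,\ \pi\ii\,\bt+r_a(m)],\ 1\otimes h'\big].$$
Suppose that $h,h'$ agree on an open set with $f\in\mc O(V)$ and $g\in\mc O(W)$. Equivariance gives $[f,x]=\rho(x)f$ and $[y,g]=-\rho(y)g$ for $x,y\in\g_\CC$. So, by \eqref{e:AKM} and \eqref{e:bracket}, on that set
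\begin{equation}\label{e:match}
\{h,h'\}_a=\big(-\pi_a+2\pi\ii\rho(r_a)-2\pi^2\rho(\bt)\big)(df,dg)=\{f,g\}_{\mathbf a}.
\end{equation}

A continuous function $\chi$ on $\Al$ defines an endomorphism of every object, equal to $\chi(\mu/k)$ on $\LL(\mu)$. On $V_k\boxtimes X$ we always let $\chi$ act through the factor $X$.

\begin{proposition}\label{p:chart}
The maps $T_a$ have the following properties.
\begin{enumerate}
\item $\|T_a(h)\|\leq(1+O(1/k))\sup\|h\|$, and $T_a(h^*)=T_a(h)^*+O(1/k)$.
\item Statements (\ref{m3}), (\ref{m4}) and (\ref{m5}) of Theorem~\ref{main} hold for $H_a$ and $T_a$, with the bracket $\{\cdot,\cdot\}_a$ and with $\Phi=\exp(2\pi\ii a)\exp(2\pi\ii m)$.
\item There is a positive continuous function $v_a$ on $\st(a)$ such that, for $\chi$ supported in $\Al_a(2)$,
$$k^{-\dim M/2}\on{Tr}\big(\chi T_a(h)\big)\longrightarrow\int_{Y_a}\chi(\xi)\,v_a(\xi)\on{tr}h\ \omega_a^n/n!\,.$$
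\end{enumerate}
\end{proposition}
\begin{proof}
Part (1) follows from Lemma~\ref{l:unit}. The product formula follows from B-2. Under $J_{V,W,H_a}$, the morphisms $1\boxtimes T_a(h')$ and $T_a(1\otimes h')$ become $1\otimes\tT(h')$ and $\Psi(1\otimes\tT(h'))\Psi^{-1}$. These differ by $O(1/k)$, which completes (\ref{m3}).

By \eqref{e:B} and Lemma~\ref{l:loc}, $B=\tT(m)+o(1)$, where $m$ acts on the finite dimensional factor. Expanding in power series and using B-2, we get $e^{\tau B}=\tT(e^{\tau m})+o(1)$ for each $\tau\in\CC$. With \eqref{e:mon}, this proves (\ref{m5}).

It also shows that $e(z)=\tT(e^{\mathrm{cl}}(z))+o(1)$ for each $z$, where $e^{\mathrm{cl}}$ is obtained from \eqref{e:e} by replacing $B$ with $1\otimes m$. At a point where $m=\xi-a\in\h$,
$$e^{\mathrm{cl}}(z)=\sum_\alpha\ \sum_{n>-\alpha(a)}z^{\alpha(\xi)+n-1}\,x_{-\alpha}\otimes x_\alpha+(\text{a symmetric tensor}).$$
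Both $e$ and $e^{\mathrm{cl}}$ are bounded by $Cz^{\epsilon/2-1}$. Integrating termwise and comparing with \eqref{e:r}, we find $\int_0^1(e^{\mathrm{cl}}-e^{\mathrm{cl}}_{21})\,dz=r_a(m)$. By equivariance this holds on all of $\bY_a$. Dominated convergence in \eqref{e:R} now gives
$$R=1+k^{-1}\tT\big(\pi\ii\,\bt+r_a(m)\big)+o(1/k).$$
Under $J_{V,W,H_a}$, the braided commutator of $T_a(h)$ and $T_a(h')$ becomes $[R^{-1}\tT(h\otimes1)R,\ \tT(1\otimes h')]$. By B-2 this equals
$$\frac1k\,\tT\Big(\frac{\pi_a(dh,dh')}{2\pi\ii}+\big[[h\otimes1,\pi\ii\,\bt+r_a(m)],1\otimes h'\big]\Big)+o(1/k),$$
which is $\frac{\ii}{2\pi k}\tT(\{h,h'\}_a)+o(1/k)$. Conjugation by $\Psi$ changes it only by $O(k^{-2})$. This proves (\ref{m4}).

For part (3), divide \eqref{e:qdim} by Weyl's formula for $\dim E_a(\eta)$. Uniformly on compact subsets of $\st(a)$, the quotient is $k^{(\dim G-\dim G_a)/2}\big(v_a(\eta/k)+O(1/k)\big)$. Here $v_a$ is a positive constant times
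$$\prod_{\alpha>0}\sin\pi\alpha(\xi)\Big/\prod_{\gamma>0,\ \gamma(a)=0}\gamma(\xi),$$
which is smooth and positive on $\st(a)$. On $V\otimes E_a(\mu)$ we may replace $v_a(\eta/k)$ by $v_a(\mu/k)$, with error $O(1/k)$. By Lemma~\ref{l:loc}, the operator $(\chi v_a)(\mu/k)$ on $\mc H_a$ is $\tT((\chi v_a)(\xi))+o(1)$. Now apply B-2 and B-3, approximating continuous functions by smooth ones, and use $\dim M=2n+\dim G-\dim G_a$.
\end{proof}

\subsection{Comparing two charts}
Choose a smooth invariant function $\theta_a$ on $\bY_a$ that equals $1$ over $\Al_a(3)$ and is supported over $\Al_a(4)$. For $f\in\mc O(V)$, let $\bar f\in\End_G(V)$ be its mean with respect to a fixed invariant probability measure on $M$. Put
$$f_a=\bar f+\theta_a(f-\bar f)\ \in C^\infty(\bY_a,\End V)^{K_a}.$$
Then $f_a=f$ over $\Al_a(3)$, and $1_a=1$.

\begin{proposition}\label{p:compare}
Suppose that $b$ precedes $a$. For $\mu/k\in\Al_a(2)\cap\Al_b(2)$ there are isomorphisms $U_{ab}:N_b(\mu)\to N_a(\mu)$ with the following properties, uniformly in $\mu$.
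\begin{enumerate}
\item $U_{ab}$ is almost unitary.
\item If $c$ precedes $b$ and also $\mu/k\in\Al_c(2)$, then $U_{ab}U_{bc}=U_{ac}+O(1/k)$.
\item Let $X$ be the part of $H_b$ supported in $\Al_a(2)\cap\Al_b(2)$, and regard $U_{ab}$ as a morphism $X\to H_a$. Then $(1\boxtimes U_{ab})^*T_a(f_a)(1\boxtimes U_{ab})$ differs by $O(1/k)$ from the compression of $T_b(f_b)$ to $V_k\boxtimes X$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $Z$ be the part of $Y_b$ over $\Al_a(3)\cap\Al_b(3)$. The corresponding part of $Y_a$ is $K_a\times_{K_b}Z$. Its Liouville measure is the image of $p(z)\,dg\,dz$. Here $dg$ is normalized Haar measure, $dz$ is Liouville measure, and $p$ is smooth and positive near the closure of $Z$.

\emph{The induction map.} Let $\mc G=\bigoplus E_b(\mu)\otimes\mc M(\mu)$ be the sum of those isotypic components of the $L^2$ forms on $\bY_b$ with $\mu/k\in\Al_a(2)\cap\Al_b(2)$. Put $\mc G^\uparrow=\bigoplus E_a(\mu)\otimes\mc M(\mu)$, and let $P:\mc G^\uparrow\to\mc G$ be the orthogonal projection. Let $d$ act on the $\mu$-component by $d_\mu=(\dim E_a(\mu)/\dim E_b(\mu))^{1/2}$. For $x\in\mc G^\uparrow$ define a form on $\bY_a$ by
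$$(Ix)(g\cdot z)=p(z)^{-1/2}\,g\cdot(dPg^{-1}x)(z),\qquad g\in K_a,\ z\in Z,$$
and by zero elsewhere. Here forms on $Z$ are extended by zero in the normal directions. The map $I=I_{ab}$ is $K_a$-equivariant and commutes with functions of $\xi$. By Schur orthogonality, $\int gP^*d^2Pg^{-1}dg=1$. Hence $I^*I$ is multiplication by the indicator function of $Z$.

We have $X^b\subset\mc G$ and $X^a\subset\mc G^\uparrow$. We claim that
\begin{equation}\label{e:near}
\|(1-\Pi_a)Ix\|\leq Ck^{-1/2}\|x\|\qquad(x\in X^a).
\end{equation}
Let $\theta$ be a smooth cutoff, depending only on $\xi$, that is compactly supported in $Z$ and equals $1$ near the closure of $\Al_a(2)\cap\Al_b(2)$. By \eqref{e:loc}, $Ix-\theta Ix=O(k^{-1/2})\|x\|$. By the spectral gap in B-1, it suffices to show that $\|D(\theta Ix)\|\leq C\|x\|$.

Pull back to $K_a\times Z$. For $y\in\g_a\cap\g_b^\perp$ we have $(m_a,y)=0$ on $Z$. So by \eqref{e:kostant}, the connection of the line bundle in the direction $y$ is the plain left-invariant derivative. Up to a bundle endomorphism independent of $k$, the operator $D$ is therefore a sum of three terms:
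\begin{itemize}
\item The Dirac operator of $Z$. It kills $dPg^{-1}x\in\mc H_b$, leaving only the derivative of $\theta p^{-1/2}$.
\item Derivatives along $\n_{ab}$, followed by contraction in normal directions. These vanish, since $Ix$ has normal degree zero.
\item Derivatives along $\n_{ab}^\dagger$, followed by exterior multiplication. These vanish, since $P\n_{ab}^\dagger=0$.
\end{itemize}
This proves \eqref{e:near}.

\emph{Proof of (1).} Put $U=\Pi_aI|_{X^a}$. It is equivariant, so it is given by maps $U_{ab}:N_b(\mu)\to N_a(\mu)$. By \eqref{e:near} and \eqref{e:loc}, $U^*U=1+O(1/k)$. The two spaces have the same dimension by \eqref{e:QR}, so $U_{ab}$ is an isomorphism.

\emph{Proof of (2).} Regard the maps $I$ as maps of multiplicity spaces. From the defining formula, $I_{ab}I_{bc}$ is $I_{ac}$ multiplied by the indicator function of $\Al_a(3)\cap\Al_b(3)\cap\Al_c(3)$. For unit vectors $s\in N_c(\mu)$ and $s'\in N_a(\mu)$,
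$$\langle s',U_{ab}U_{bc}s\rangle=\langle s',I_{ab}I_{bc}s\rangle-\big\langle(1-\Pi_b)I_{ab}^*s',\,(1-\Pi_b)I_{bc}s\big\rangle.$$
The first term is $\langle s',U_{ac}s\rangle+O(1/k)$, by Lemma~\ref{l:loc} applied to both vectors. For the second, write $s'=U_{ab}s''$. Then $s'=I_{ab}s''+O(k^{-1/2})$, and so $I_{ab}^*s'=s''+O(k^{-1/2})$. With \eqref{e:near}, both factors of the second term are $O(k^{-1/2})$.

\emph{Proof of (3).} Since $[D,f_a]$ is bounded, B-1 gives $\|(1-\Pi_a)f_a\Pi_a\|=O(k^{-1/2})$, and likewise for $f_a^*$. Together with \eqref{e:near} this yields
$$U^*\tT(f_a)U=I^*f_aI+O(1/k)\qquad\text{on }V\otimes X^a.$$
Let $A$ be the compression of $\tT(f_b)$ to $V\otimes X^b$. Using $f(g\cdot z)=gf(z)g^{-1}$, the definition of $I$, and \eqref{e:loc}, we get
$$I^*f_aI=\mc E(A)+O(1/k),\qquad\mc E(A)=\int_{K_a}g\,P^*d\,A\,d\,P\,g^{-1}dg.$$
Here $g$ acts diagonally on $V\otimes X^a$. The map $\mc E$ is positive and $\mc E(1)=1$.

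Decompose $V\otimes X^a=\bigoplus E_a(\eta)\otimes\mc M'(\eta)$, so that $\Sigma=\bigoplus E_b(\eta)\otimes\mc M'(\eta)$. Averaging an operator over $K_a$ replaces its $\eta$-th diagonal block by the normalized partial trace over $E_a(\eta)$. Split that trace into the trace over $E_b(\eta)$ and the trace over its orthogonal complement. Our operator commutes with $K_b$, and $P|_\Sigma=Q^*$. So on the $\eta$-th summand of $\Sigma$,
$$\mc E(A)=d_\eta^{-2}\,Q\,dAd\,Q^*+\mc E'(A),$$
where $\mc E'$ is again a positive map.

By Weyl's formula, $d_\mu^2$ is a constant times a product of affine functions of $\mu$, one for each root of $\n_{ab}$. Each of them is bounded below by a positive multiple of $k$. Hence $d_\mu/d_\eta=1+O(1/k)$ when $\eta-\mu$ is a weight of $V$. The first term is therefore $QAQ^*+O(\|A\|/k)$. Taking $A=1$ and using Lemma~\ref{l:Q}, we find $\mc E'(1)=O(1/k)$. By positivity, $\mc E'(A)=O(\|A\|/k)$ for all $A$. Thus
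$$U^*\tT(f_a)U\big|_\Sigma=QAQ^{-1}+O(1/k).$$
Conjugate by $J^a_{V,X}$ and use $J^aQ=J^b$. The left side becomes the restriction of $(1\boxtimes U_{ab})^*T_a(f_a)(1\boxtimes U_{ab})$ to the top at $b$. The main term on the right becomes the restriction of the compression of $T_b(f_b)$. Restriction to tops preserves norms, so (3) follows.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}\label{s:proof}
For each weight $\mu\in k\Al$, let $c$ be the first chart with $\mu/k\in\Al_c(2)$. Put $N(\mu)=N_c(\mu)$ and
$$H_k=\bigoplus_\mu\LL(\mu)\otimes N(\mu).$$
Statement (\ref{m1}) follows from \eqref{e:QR}.

For $\mu/k\in\Al_a(2)$, let $w_a:N(\mu)\to N_a(\mu)$ be the unitary part of $U_{ac}$, where $U_{cc}=1$. Put $w_a=0$ for the other $\mu$. By Proposition~\ref{p:compare}, $w_a=U_{ab}w_b+O(1/k)$ on overlaps. Regard $w_a$ as a morphism $H_k\to H_a$, and define
$$A_{a,+}(f)=(1\boxtimes w_a)^*\,T_a(f_a)\,(1\boxtimes w_a),\qquad A_{a,-}(f)=A_{a,+}(f^*)^*.$$
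Choose smooth real functions $\chi_a$, compactly supported in $\Al_a(2)$, with $\sum\chi_a^2=1$ on $\Al$. For an index $p=(a,\pm)$ put $\chi_p=\chi_a/\sqrt2$. We set
$$T_k(f)=\sum_p\chi_p\,A_p(f)\,\chi_p.$$
Statement (\ref{m2}) follows from this formula and the naturality of $J$.

We record three properties of the $A_p$.
\begin{enumerate}
\renewcommand{\labelenumi}{G-\arabic{enumi}}
\item $[\chi_q,A_p(f)]=O(1/k)$.
\item $\chi_p\chi_q\big(A_p(f)-A_q(f)\big)=O(1/k)$.
\item Statements (\ref{m3}), (\ref{m4}) and (\ref{m5}) hold with $A_p$ in place of $T_k$, after multiplication on both sides by $\chi_p$.
\end{enumerate}
By Lemma~\ref{l:iso}, $A_p(f)$ connects the summands indexed by $\mu$ and $\mu'$ only if $\mu-\mu'$ lies in a finite set depending on $V$. This gives G-1. It also shows that, for large $k$, the truncation to $\Al_a(2)$ has no effect on products that are multiplied by $\chi_a$. Then G-2 follows from Propositions~\ref{p:compare}(3) and~\ref{p:chart}(1).

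For $p=(a,+)$, G-3 follows from Proposition~\ref{p:chart}(2). Indeed, $f_af'_a$ agrees with $(ff')_a$ over $\Al_a(3)$, and so does $\{f_a,g_a\}_a$ with $(\{f,g\}_{\mathbf a})_a$, by \eqref{e:match}. By \eqref{e:loc}, changing a function outside $\Al_a(3)$ changes the compressed operator by $O(1/k)$. For $p=(a,-)$, statements (\ref{m3}) and (\ref{m5}) follow because $A_{a,-}=A_{a,+}+O(1/k)$. Statement (\ref{m4}) follows by taking adjoints, since $\hat\sigma$ is unitary and $\mathbf a$ is real.

Now let $\iota:H_k\to\bigoplus_pH_k$ be the isometry with components $\chi_p$, and let $\mathbf A(f)=\bigoplus_pA_p(f)$. Then $T_k(f)=\iota^*\mathbf A(f)\iota$. By G-1 and G-2,
$$A_p(f)\chi_p-\chi_pT_k(f)=\sum_q\chi_p\chi_q^2\big(A_p(f)-A_q(f)\big)+O(1/k)=O(1/k).$$
The same holds for the adjoints. Hence
\begin{equation}\label{e:block}
[\iota\iota^*,\mathbf A(f)]=O(1/k).
\end{equation}
If two bounded families $\mathbf F$ and $\mathbf G$ both commute with $\iota\iota^*$ up to $O(1/k)$, then
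\begin{equation}\label{e:square}
\iota^*\mathbf F\mathbf G\iota-(\iota^*\mathbf F\iota)(\iota^*\mathbf G\iota)=\iota^*\mathbf F(1-\iota\iota^*)\cdot(1-\iota\iota^*)\mathbf G\iota=O(k^{-2}).
\end{equation}
Applying this to $\mathbf A(f)$ and $\mathbf A(f')$ and using G-3, we obtain the product formula in (\ref{m3}). The associator, the braiding and $\jmath$ commute with $\iota$ by naturality. So G-3 also gives the second formula in (\ref{m3}), and (\ref{m5}). For the same reason, \eqref{e:block} holds for $\mathbf F=\hat\sigma^{-1}(1\boxtimes\mathbf A(f))\hat\sigma$ and for $\mathbf G=1\boxtimes\mathbf A(g)$. Then \eqref{e:square} gives
$$[T_k(f),T_k(g)]_\sigma=\sum_p\chi_p\,[A_p(f),A_p(g)]_\sigma\,\chi_p+O(k^{-2}),$$
and (\ref{m4}) follows from G-3.

It remains to prove (\ref{m6}). Let $\nu$ be the invariant measure on $M$ whose integral on an invariant function is obtained by integrating against $\chi_a(\xi)^2v_a(\xi)\,\omega_a^n/n!$ on $Y_a$ and summing over $a$. It has full support. The trace formula follows from Proposition~\ref{p:chart}(3) and the cyclicity of the trace.

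Proposition~\ref{p:chart}(1) gives $\limsup\|T_k(f)\|\leq\sup\|f\|$, because $\|f_a\|\leq\sup_M\|f\|$ pointwise. Conversely, for each $N\geq1$, positivity of the trace together with (\ref{m2}) and (\ref{m3}) gives
$$\liminf\|T_k(f)\|^{2N}\geq\lim\frac{\on{Tr}\big((T_k(f)^*T_k(f))^N\big)}{\on{Tr}T_k(1_V)}=\frac{\int\on{tr}(f^*f)^N\,d\nu}{\nu(M)\dim V}.$$
Take $2N$-th roots and let $N\to\infty$. The right side tends to $\sup\|f\|$. \qed

\section{Examples}\label{s:ex}

\subsection{Conjugacy classes}
Suppose that $k_0a$ is a weight, and let $M$ be the conjugacy class of $\exp(2\pi\ii a)$. The cross-section $Y_a$ is a point, and $H_k=\LL(ka)$. Theorem~\ref{main} says that the algebras $\LL(ka)\boxtimes\overline{\LL(ka)}$ converge to the functions on $M$, with their norm and their quasi-Poisson bracket. These algebras are the fuzzy conjugacy classes of \cite{ARS}.

\begin{remark}[Symplectic Parallel]
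The corresponding statement for a coadjoint orbit is Berezin's approximation of its functions by the matrix algebras of the representations with highest weights $k\mu$.
\end{remark}

\subsection{The four-sphere}
The sphere $S^4$ is a quasi-Hamiltonian $SU(2)$-manifold, prequantized at every level, and all its reduced spaces are points; see \cite{Mei3}. Hence
$$H_k=\LL(0)\oplus\LL(1)\oplus\dots\oplus\LL(k).$$
Its quantum dimension grows like $k^2$, as (\ref{m6}) requires. Thus $S^4$ has a Berezin--Toeplitz quantization in $\mc C_k$, although it has no symplectic structure and no almost complex structure.

\subsection{Moduli spaces of flat connections}
For $V=W=\CC$, the observables are the invariant functions, and the braided commutator is the ordinary one. Each $T_k(f)$ acts on the multiplicity space $N(0)$, and
$$[T_k(f),T_k(g)]=\frac1{2\pi\ii k}T_k\big(\pi_M(df,dg)\big)+o(1/k).$$
By Lemma~\ref{l:loc}, the norm of $T_k(f)$ on $N(0)$ tends to zero if $f$ vanishes on $\Phi^{-1}(e)$. So we obtain an asymptotic representation of the Poisson algebra of the reduced space $\Phi^{-1}(e)/G$. It acts on Hilbert spaces of dimension $\on{RR}_k(0)$, however singular that space is.

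In particular, let $M=G^{2N}$ be the fusion product of $N$ doubles \cite{AMM}, which is prequantized at level one. The reduced space is the moduli space of flat $G$-connections on a closed surface of genus $N$, and $\dim N(0)$ is the Verlinde number \cite{MW,Mei2}. The theorem quantizes $M$ itself, before reduction. Its observables include the holonomies along based loops, in any representation of $G$.

\end{document}
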